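\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\eps{\varepsilon}
\def\um{\overline{m}}
\def\lm{\underline{m}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand\dotprod[2]{\langle #1 , #2 \rangle}
\newcommand\supp{\operatorname{supp}}
\newcommand\spec{\operatorname{spec}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem-p}{Theorem P}

\begin{document}

\title{Spectral gaps and Poisson's summation formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex measure on $\R$ with uniformly discrete support is carried by finitely many arithmetic progressions as soon as its spectrum has gaps of a fixed length that occur with positive density. In $\R^n$, finitely many lattices suffice whenever the spectrum has, on average, dimension less than one. This threshold is sharp.
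\end{abstract}

\maketitle

\section{Introduction}

This paper asks how thin the spectrum of a measure with uniformly discrete support can be, if the support is not built from lattices.

The model case is Poisson's formula: the sum of unit masses on a lattice has its spectrum on the dual lattice. Lev and Olevskii \cite{lo15} proved a converse. If the support and the spectrum of a measure on $\R$ are both uniformly discrete, then the support lies in finitely many translates of one lattice. They obtained the same result in $\R^n$ for positive measures.

For signed measures in the plane one lattice is not enough, by an example of Favorov \cite{fa16}. Whether several lattices always suffice was asked in \cite{lo17} and again in \cite{lr}.

The hypotheses have since been relaxed in several ways. On the line, one of the two sets may be a finite union of uniformly discrete sets \cite{lo17}, and measures may be replaced by distributions \cite{lr}. A discrete closed spectrum is enough for positive-definite measures \cite{lo17}. Baake, Strungaru and Terauds \cite{bst} treated measures on model sets whose spectrum has finite density. Favorov \cite{fa19} allowed a dense set of atoms in the spectrum, provided that the masses of the measure stay away from zero.

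In the opposite direction, Kurasov and Sarnak \cite{ks} found non-periodic measures with uniformly discrete support and discrete closed spectrum. Such measures with unit masses, or with positive integer masses, have now been classified by Alon and Kummer \cite{ak} and by Wei \cite{wei}.

In these results the Fourier transform is concentrated on a countable set. Our goal is to show that this is not what produces the lattices. It is enough that the spectrum has gaps which cut it into bounded pieces. On the line, such a spectrum may fill any proportion less than one of the frequency axis. The masses are arbitrary complex numbers in every dimension, and we also bound the number of lattices.

\section{Results}

Write $d(\Lam)$ for the infimum of the distances between distinct points of a set $\Lam\subset\R^n$. The set is uniformly discrete (u.d.) when $d(\Lam)>0$. Throughout the paper
\begin{equation}\label{mu}
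\mu=\sum_{\lam\in\Lam}a_\lam\delta_\lam,\qquad a_\lam\in\C\setminus\{0\},\qquad d(\Lam)>0,
\end{equation}
is a non-zero temperate distribution. Its spectrum $S$ is the closed support of $\ft\mu$, and $S_\delta$ is the open $\delta$-neighborhood of $S$. We do not assume that $\ft\mu$ is a measure. The densities $D_\#$, $D^+$ of a discrete set, and the lower uniform density $\lm$ of a measurable set, are defined in Section \ref{secprel}.

\begin{theorem}\label{thm1}
Let $\mu$ be a measure on $\R$ of the form \eqref{mu}. Suppose that $\R\setminus S$ contains a family of disjoint open intervals of length $a>0$ whose centers have positive density $D^+$. Then $\Lam$ is covered by at most $D_\#(\Lam)/a$ arithmetic progressions.
\end{theorem}

Thus either $\Lam$ is covered by finitely many progressions, or $\lm(S_\delta)=1$ for every $\delta>0$. The progressions may have incommensurable differences, see Section \ref{secrem}.

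\begin{theorem}\label{thm2}
For each $n>1$ there are constants $c,C>0$ with the following property. Let $\mu$ be a measure on $\R^n$ of the form \eqref{mu}, and suppose that
\begin{equation}\label{thin}
\lm(S_\delta)<c\,\bigl(\delta\, d(\Lam)\bigr)^{n-1}
\end{equation}
for at least one $\delta\in(0,1/d(\Lam)]$. Then $\Lam$ is covered by at most $C D_\#(\Lam)\,\delta^{-n}$ translated lattices.
\end{theorem}

A u.d.\ spectrum has $\lm(S_\delta)=O(\delta^n)$, while the theorem needs only $o(\delta^{n-1})$. The exponent $n-1$ is optimal. Indeed, take a u.d.\ set $A\subset\R$ that is infinite and linearly independent over $\Q$, and put unit masses on $\Z^{n-1}\times A$. This set generates a group of infinite rank, so finitely many translated lattices cannot cover it. The spectrum lies in $\Z^{n-1}\times\R$, so $\lm(S_\delta)=O(\delta^{n-1})$.

The next result allows a thick spectrum in every dimension.

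\begin{theorem}\label{thm3}
Let $\mu$ be a measure on $\R^n$, $n\ge1$, of the form \eqref{mu}. Suppose that for some $\delta>0$ the connected components of $S_\delta$ have uniformly bounded diameters. Then $\Lam$ is covered by at most $C D_\#(\Lam)\,\delta^{-n}$ translated lattices, where $C$ depends only on $n$.
\end{theorem}

The special case of a u.d.\ spectrum is the statement asked for in \cite{lo17,lr}, with at most $C\,(d(\Lam)\,d(S))^{-n}$ lattices.

The bound in Theorem \ref{thm1} is exact, and the one in Theorem \ref{thm3} is exact up to the constant. To see this, put unit masses on $\Z^n+\{\theta_1,\dots,\theta_N\}$, where $\theta_i-\theta_j\notin\Q^n$ for $i\neq j$. Then $S\subset\Z^n$ and $D_\#(\Lam)=N$. A translated lattice can meet at most one of the $N$ cosets in a set of positive upper density, so $N$ lattices are needed.

\section{Preliminaries}\label{secprel}

\subsection{Notation}
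We use the normalization
$\ft\varphi(\xi)=\int\varphi(x)e^{-2\pi i\dotprod{\xi}{x}}dx$.
The open ball of radius $R$ about the origin is $B_R$. Lebesgue and Haar measures are written $|\cdot|$, and $\|\nu\|$ is the total variation of a measure $\nu$. All lattices have full rank. The letters $c,C$ stand for positive constants that may change from line to line.

\subsection{Densities}
For a discrete set $\Lam$ and a measurable set $E$ we put
\begin{gather*}
D_\#(\Lam)=\liminf_{R\to\infty}\frac{\#(\Lam\cap B_R)}{|B_R|},\qquad
D^+(\Lam)=\limsup_{R\to\infty}\,\sup_x\frac{\#(\Lam\cap(x+B_R))}{|B_R|},\\
\um(E)=\limsup_{R\to\infty}\,\sup_x\frac{|E\cap(x+B_R)|}{|B_R|},\qquad
\lm(E)=1-\um(\R^n\setminus E).
\end{gather*}
The density $D_\#$ is super-additive on disjoint sets, and $\um$ is sub-additive.

\subsection{Interpolation}
The masses in \eqref{mu} grow at most polynomially \cite[Lemma 1]{lo15}. We also need the following fact, which goes back to Ingham and Kahane; see \cite[Section 4.3]{lo15} or \cite[Section 3]{lo17}.

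\begin{lemma}\label{interp}
There is $C_0=C_0(n)\ge2$ such that the following holds with $\rho=C_0/d(\Lam)$. For every point $\lam$ of a u.d.\ set $\Lam$ there is a Schwartz function $\varphi_\lam$ with spectrum in $B_\rho$, which equals $1$ at $\lam$ and vanishes on the rest of $\Lam$.
\end{lemma}

\subsection{Polynomials and entire functions}
Let $P$ be a polynomial on $\R^n$ of degree at most $q$, with $\sup_{B_r}|P|=1$. Then
\begin{gather}
|P(x)|\le(2|x|/r)^q,\qquad |x|\ge r,\label{cheb}\\
\bigl|\{x\in B_r:|P(x)|\ge2^{-q/2}\}\bigr|\ge c(n)\,|B_r|.\label{remez}
\end{gather}
The first estimate is Chebyshev's inequality on lines through the origin. The second follows from the Remez inequality of Brudnyi and Ganzburg \cite{bg}. It states that if $E\subset B_r$ and $|E|=(1-\theta^n)|B_r|$, then $\sup_{B_r}|P|\le T_q\bigl(\frac{1+\theta}{1-\theta}\bigr)\sup_E|P|$, where $T_q$ is the Chebyshev polynomial.

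Let $g\not\equiv0$ be an entire function of exponential type on $\C$. We use two classical properties, see \cite[Chapters I and V]{lev}. First, there are arbitrarily large circles $|\zeta|=r$ on which $|g|\ge e^{-Cr}$. Second, if $g$ is bounded on $\R$, then $\log|g(t)|/(1+t^2)$ is integrable.

\begin{lemma}\label{small}
Let $F\not\equiv0$ be an entire function of exponential type on $\C^n$, bounded on $\R^n$. Then for each $\eps>0$,
\[
\bigl|\{x\in B_R:|F(x)|\le e^{-\eps R}\}\bigr|=o(R^n),\qquad R\to\infty .
\]
\end{lemma}

\begin{proof}
Fix $x_0\in\R^n$ with $F(x_0)\neq0$. For a unit vector $v$ put $g(t)=F(x_0+tv)$. The second property gives $\int_0^{2R}|\log|g||\,dt=o(R^2)$. Hence $|g|\le e^{-\eps R}$ only on a subset of $[0,2R]$ of measure $o(R)$. Now integrate in polar coordinates about $x_0$ and use bounded convergence.
\end{proof}

\subsection{Integer points}
The following estimate is proved in \cite{pila}.

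\begin{theorem-p}[Pila]
Let $Z\subset\C^r$ be an irreducible algebraic variety defined over $\R$, of dimension $s\ge1$ and degree $p$. Then for every $\eps>0$ the number of points $k\in Z\cap\Z^r$ with $|k|\le R$ is $O(R^{s-1+1/p+\eps})$.
\end{theorem-p}

\section{Spectral gaps}\label{secgap}

\subsection{}
Fix a bounded open set $\Omega\subset\R^n$ and a number $\delta>0$. For a finite measure $\nu$ define
\[
[\nu](x)=\int_\Omega\ft\nu(\xi)\,e^{2\pi i\dotprod{\xi}{x}}\,d\xi .
\]
This is an entire function of exponential type, bounded on $\R^n$ by $|\Omega|\,\|\nu\|$. We say that $\nu$ is \emph{split} if $\ft\nu$ vanishes on the shell $\partial\Omega+B_\delta$.

If $\nu$ is split and $\varphi$ is a Schwartz function with spectrum in $B_{\delta/2}$, then
\begin{equation}\label{module}
[\varphi\nu]=\varphi\cdot[\nu].
\end{equation}
Indeed, the part of $\ft\nu$ inside $\Omega$ stays inside after convolution with $\ft\varphi$, and the part outside stays outside.

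\subsection{}
The next lemma is the source of all the rigidity in this paper. In its proof we damp a polynomial by a high power of a band-limited function, a device taken from \cite[Section 4.1]{lo15}.

\begin{lemma}\label{rank}
Let $\nu$ be a finite measure on a u.d.\ set $\Lam$. Let $\alpha_i,\beta_j$ $(1\le i,j\le m)$ be unimodular functions on $\Lam$ such that all the measures $\alpha_i\beta_j\nu$ are split. If the function
\[
F=\det\bigl([\alpha_i\beta_j\nu]\bigr)_{i,j=1}^m
\]
is not identically zero, then $D_\#(\Lam)\ge c(n)\,m\,\delta^n$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\psi$ with $\psi(0)=1$ and spectrum in $B_1$, and a constant $b=b(n)$ with $|\psi(x)|\le b/|x|$. For large $R$ put
\[
q=\Bigl\lfloor\frac{\delta R}{32\,b}\Bigr\rfloor,\qquad w(x)=\psi\Bigl(\frac{\delta x}{2q}\Bigr)^q .
\]
Then $w(0)=1$, and $w$ has spectrum in $B_{\delta/2}$. It suffices to show that $\#(\Lam\cap B_R)\ge mq^n/n!$ for all large $R$.

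Suppose that this fails for arbitrarily large $R$. For such $R$, a count of dimensions gives polynomials $P_1,\dots,P_m$ of degree at most $q$ with
\[
\sum_iP_i(\lam)\alpha_i(\lam)=0\quad(\lam\in\Lam\cap B_R),\qquad \max_i\,\sup_{B_{R/2}}|P_i|=1 .
\]
Let $y\in B_{R/2}$. By \eqref{cheb}, for $|x|\ge R$ we have
\[
|P_i(x)\,w(x-y)|\le\Bigl(\frac{4|x|}{R}\Bigr)^q\Bigl(\frac{4bq}{\delta|x|}\Bigr)^q\le2^{-q}.
\]
For each $j$, the measure $\sum_iP_i\,w(\cdot-y)\,\alpha_i\beta_j\nu$ vanishes in $B_R$, so its total variation is at most $m2^{-q}\|\nu\|$. Apply \eqref{module} and evaluate at $y$. This gives
\[
\Bigl|\sum_iP_i(y)\,[\alpha_i\beta_j\nu](y)\Bigr|\le C2^{-q},\qquad 1\le j\le m,
\]
with $C$ independent of $R$ and $y$. By Cramer's rule, $|P_iF|\le C2^{-q}$ on $B_{R/2}$ for every $i$. By \eqref{remez}, it follows that $|F|\le C2^{-q/2}$ on a fixed proportion of $B_{R/2}$. This contradicts Lemma \ref{small}.
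\end{proof}

\section{Characters and algebraic relations}\label{secalg}

\subsection{}
In this section we assume that the masses $a_\lam$ decay faster than any power of $|\lam|$, and that $\Omega$ contains the ball $B_\rho$ of Lemma \ref{interp}. Then for any finite measure $\nu$ on $\Lam$ and any polynomial $p$,
\begin{equation}\label{recover}
p(\lam)\,\nu(\{\lam\})=\int p\,\varphi_\lam\,d\nu=\int_{\R^n} p(x)\,\varphi_\lam(x)\,[\nu](x)\,dx ,
\end{equation}
because $p\varphi_\lam$ has spectrum in $B_\rho$. In particular, $[\nu]$ determines $\nu$.

Let $G$ be the group generated by $\Lam$, with the discrete topology, and let $K$ be its compact group of characters. For $\chi\in K$ write $\chi\mu=\sum\chi(\lam)a_\lam\delta_\lam$. The function $[\chi\mu](z)$ is continuous on $K\times\C^n$, and the set
\[
Y=\{\chi\in K:\ \chi\mu\text{ is split}\}
\]
is closed. Our aim in this section is the following result.

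\begin{proposition}\label{alg}
Suppose that $|Y|>0$. Then:
\begin{enumerate}
\item[(i)] For every homomorphism $\ell:G\to\R$ there is a polynomial
\begin{equation}\label{Q}
Q(x,y)=y^m+\sum_{k=1}^mq_k(x)\,y^{m-k},\qquad \deg q_k\le k,
\end{equation}
such that $Q(\lam,\ell(\lam))=0$ for all $\lam\in\Lam$.
\item[(ii)] The group $G$ is finitely generated.
\end{enumerate}
\end{proposition}

The proof rests on a principle familiar from Kronecker's theorem on Hankel matrices and from Levi-Civita's functional equation: if a kernel $f(s+t)$ has finite rank, then $f$ is an exponential polynomial. Here the kernel is available only on a set of positive measure.

\subsection{}
Below, $H$ is either $\R$ or a metrizable profinite abelian group, written additively. Density points in $H$ are taken with respect to intervals, or to a decreasing basis of open subgroups. In both cases almost every point of a measurable set is a density point. We begin with a standard majority argument.

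\begin{lemma}\label{additive}
Let $T\subset H$ have density one at $0$. Let $L$ be a bounded map from $T$ to a Banach space, such that $L(s+t)=L(s)+L(t)$ for almost all pairs $(s,t)$ with $s,t,s+t\in T$. Then for almost all $t\in T$ near $0$ we have $L(t)=tv$ with a fixed vector $v$ if $H=\R$, and $L(t)=0$ if $H$ is profinite.
\end{lemma}

\begin{proof}
After removing a null set from $T$, the identity holds for every $s\in T$ and almost every admissible $t$. Let $V_k=(-kr,kr)$ if $H=\R$. Otherwise let all the $V_k$ be one and the same open subgroup. We choose them so that $|V_4\setminus T|<|V_1|/10$.

For $t\in V_1$ pick $s\in V_2$ with $s,s+t\in T$, and set $\widetilde L(t)=L(s+t)-L(s)$. For almost every $u$ with $u,u+t,u-s\in T$ we have
\[
L(u+t)=L(s+t)+L(u-s),\qquad L(u)=L(s)+L(u-s),
\]
so $\widetilde L(t)=L(u+t)-L(u)$. Any two choices of $s$ admit a common $u\in V_1$ of this kind. Hence $\widetilde L$ is well defined.

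If $t,t',t+t'\in V_1$, choose $s\in V_1$ with $s,s+t,s+t+t'\in T$. This shows that $\widetilde L(t+t')=\widetilde L(t)+\widetilde L(t')$. A bounded additive map is linear on an interval, and zero on a group. Finally, a generic choice of $s$ shows that $\widetilde L=L$ on $T\cap V_1$.
\end{proof}

\subsection{}
\begin{lemma}\label{matrix}
Suppose that $|Y|>0$, and let $\gamma:H\to K$ be a continuous homomorphism. Then there are characters $\chi_{ij}$ $(1\le i,j\le m)$ and a set $T\subset H$ of density one at $0$, such that the matrices
\[
\Delta_t(z)=\bigl([\chi_{ij}\gamma(t)\mu](z)\bigr)_{i,j=1}^m
\]
have the following properties. The set $W=\{z\in\C^n:\det\Delta_0(z)\neq0\}$ is non-empty. If $H$ is profinite, then $\Delta_t=\Delta_0$ for $t\in T$. If $H=\R$, then there is a holomorphic matrix function $A$ on $W$ with
\begin{equation}\label{exp}
\Delta_t(z)=e^{2\pi i\,tA(z)}\,\Delta_0(z),\qquad t\in T,\ z\in W .
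\end{equation}
\end{lemma}

\begin{proof}
By Fubini's theorem there is $\chi\in K$ such that the closed set $E=\{t:\chi\gamma(t)\in Y\}$ has positive measure. Put $f_t=[\chi\gamma(t)\mu]$. Call a tuple $(s_1,\dots,s_m,s'_1,\dots,s'_m)\in H^{2m}$ \emph{regular} if all the sums $s_i+s'_j$ lie in $E$ and $\det(f_{s_i+s'_j})\not\equiv0$.

For $m=1$ the regular tuples have positive measure, since $f_t\not\equiv0$ by \eqref{recover}. For large $m$ there are none, by Lemma \ref{rank}. Take the largest $m$ for which they have positive measure. By Fubini's theorem we can fix a regular tuple such that
\begin{enumerate}
\item[(a)] every $s_i+s'_j$ is a density point of $E$;
\item[(b)] for almost every $(s,s')\in H^2$, adjoining $s$ and $s'$ gives a tuple that is not regular.
\end{enumerate}
Put $\chi_{ij}=\chi\gamma(s_i+s'_j)$ and $T_0=\bigcap_{i,j}(E-s_i-s'_j)$. By (a), $T_0$ has density one at $0$.

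Let $t,t',t+t'\in T_0$, and adjoin $s=s_i+t$ and $s'=s'_j+t'$. All the sums for the enlarged tuple lie in $E$. So by (b) its determinant vanishes for almost all such $(t,t')$. On $W$, this says that the $(i,j)$ entries of $\Delta_{t+t'}$ and $\Delta_t\Delta_0^{-1}\Delta_{t'}$ agree. Thus $M_t=\Delta_t\Delta_0^{-1}$ satisfies
\[
M_{t+t'}=M_tM_{t'}=M_{t'}M_t
\]
for almost all $(t,t')$ with $t,t',t+t'\in T_0$.

On any closed ball in $W$, the matrix $M_t$ tends uniformly to the identity as $t\to0$. So for small $t$ we may define $L(t)=\log M_t$ by the power series, as a bounded holomorphic function in the open ball. Lemma \ref{additive} applies to $L$. It gives $M_t=I$ in the profinite case, and $\log M_t=2\pi i\,tA$ when $H=\R$, for almost all small $t\in T_0$.

The functions $A$ obtained on different balls agree on overlaps, so they define a holomorphic function on $W$. Let $T$ be the set of those $t\in T_0$ for which the required identity holds on one fixed ball. Since $W$ is connected, it then holds on all of $W$.
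\end{proof}

\subsection{}
\begin{lemma}\label{charpoly}
In the case $H=\R$ of Lemma \ref{matrix}, the function $Q(z,y)=\det(yI-A(z))$ is a polynomial of the form \eqref{Q}.
\end{lemma}

\begin{proof}
By Newton's identities it is enough to show that $p_k=\tr A^k$ is a polynomial of degree at most $k$. Fix $z_0\in W$. It suffices to prove this on each complex line $z_0+\zeta v$, since then the Taylor series of $p_k$ at $z_0$ has no terms of degree greater than $k$.

On such a line, the entries of $\Delta_t$ and the function $g=\det\Delta_0\not\equiv0$ have exponential type in $\zeta$. By \eqref{exp}, $\|e^{2\pi itA}\|\le Ce^{C|\zeta|}/|g(\zeta)|$ for $t\in T$. Take one positive and one negative $t\in T$. We find that the eigenvalues $\kappa_j$ of $A$ satisfy
\[
|\Im\kappa_j|\le h(\zeta):=C\Bigl(1+|\zeta|+\log^+\frac1{|g(\zeta)|}\Bigr).
\]
Consequently
\begin{equation}\label{p2}
-\Re p_2\le mh^2,\qquad \sum_j|\kappa_j|^2\le\Re p_2+2mh^2 .
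\end{equation}
On the circle of small radius $r$ about a zero of $g$ we have $h=O(\log(1/r))$. There are also arbitrarily large circles $|\zeta|=r$ on which $h=O(r)$.

The mean of $\Re p_2$ over small circles about a zero of $g$ is constant. So the first inequality in \eqref{p2} shows that the mean of $|\Re p_2|$ is $O(\log^2(1/r))$. If $c_l$ are the Laurent coefficients of $p_2$ at this zero, it follows that $c_{-l}r^{-l}+\overline{c_l}\,r^l=O(\log^2(1/r))$. Hence $c_{-l}=0$ for $l>0$, and $p_2$ is entire. The same reasoning on the large circles shows that $p_2$ is a polynomial of degree at most $2$.

The second inequality in \eqref{p2} now gives $|\kappa_j|=O(\log(1/r))$ on the small circles, and $|\kappa_j|=O(r)$ on the large ones. So every $p_k$ is entire, and is a polynomial of degree at most $k$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Proposition \ref{alg}]
(i) Apply Lemmas \ref{matrix} and \ref{charpoly} with $H=\R$ and $\gamma(t)=e^{2\pi it\ell}$. For $x\in W\cap\R^n$, which is almost every $x$, let $u(t,x)$ be the $(1,1)$ entry of $e^{2\pi itA(x)}\Delta_0(x)$. Write $D_t=(2\pi i)^{-1}\partial_t$. By \eqref{exp} and the Cayley--Hamilton theorem,
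\begin{equation}\label{ode}
u(t,x)=[\chi_{11}\gamma(t)\mu](x)\quad(t\in T),\qquad Q(x,D_t)\,u(t,x)=0\quad(t\in\R).
\end{equation}
In particular, $|u(t,x)|\le C$ for $t\in T$. By \eqref{Q}, the roots of $Q(x,\cdot)$ are $O(1+|x|)$.

We claim that, with $h=c/(1+|x|)$ and $c$ small enough,
\begin{equation}\label{deriv}
|D_t^ku(t,x)|\le C(1+|x|)^k,\qquad |t|\le h,\quad 0\le k\le m .
\end{equation}
Indeed, $t\mapsto u(ht,x)$ solves a monic constant-coefficient equation of order $m$ with bounded coefficients. It is bounded by $C$ on a subset of $[-1,1]$ of measure at least $1$. Such solutions are uniformly bounded in $C^m[-1,1]$. Otherwise, after normalization, a subsequence would converge to a non-zero solution of a limiting equation which vanishes on a set of positive measure. This is impossible, since solutions are analytic.

For small $\sigma>0$ choose nodes $t_j\in T\cap[2j\sigma,(2j+1)\sigma]$, $0\le j\le m$. The divided difference of $u(\cdot,x)$ at $t_0,\dots,t_k$ is at most $C(1+|x|)^k$. This follows from \eqref{deriv} if $(2m+1)\sigma\le h$, and from the trivial bound $C\sigma^{-k}$ otherwise.

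By \eqref{recover} and \eqref{ode}, for every polynomial $p$,
\[
p(\lam)\,a_\lam\chi_{11}(\lam)\,e^{2\pi it\ell(\lam)}=\int p(x)\varphi_\lam(x)\,u(t,x)\,dx,\qquad t\in T .
\]
Take divided differences and let $\sigma\to0$. Dominated convergence yields
\[
p(\lam)\,a_\lam\chi_{11}(\lam)\,\ell(\lam)^k=\int p(x)\varphi_\lam(x)\,D_t^ku(0,x)\,dx,\qquad 0\le k\le m .
\]
Summing over the terms of $Q$ and using \eqref{ode}, we obtain $a_\lam\chi_{11}(\lam)\,Q(\lam,\ell(\lam))=0$. This proves (i).

(ii) By (i), every homomorphism $\ell$ satisfies $|\ell(\lam)|\le C_\ell(1+|\lam|)$ on $\Lam$. If $\Lam$ contained an infinite sequence $\lam_j$ linearly independent over $\Q$, we could prescribe $\ell(\lam_j)=j(1+|\lam_j|)$, a contradiction. So $G$ has a finitely generated subgroup $G_0$ such that $G/G_0$ is a torsion group.

The annihilator $H\subset K$ of $G_0$ is the dual group of $G/G_0$, hence is profinite. Apply Lemma \ref{matrix} to the inclusion $\gamma:H\to K$. We get $[\chi_{11}\gamma(t)\mu]=[\chi_{11}\mu]$ for $t$ in a set of positive measure. By \eqref{recover}, each such $\gamma(t)$ equals $1$ on $\Lam$, so $t=0$. Thus a single point of $H$ has positive measure. It follows that $H$ is finite, and so is $G/G_0$.
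\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{}
The three theorems will be deduced from one statement.

\begin{proposition}\label{main}
Let $\mu$ be of the form \eqref{mu}, and let $\Omega$ be a bounded open set containing the ball $B_\rho$ of Lemma \ref{interp}. Suppose that for some $\delta>0$ the set
\[
X=\{\xi\in\R^n:\ (\xi+\partial\Omega)\cap S_\delta=\emptyset\}
\]
satisfies $\um(X)>0$. Then $\Lam$ is covered by at most $C(n)D_\#(\Lam)\,\delta^{-n}$ translated lattices. If $n=1$, then $D_\#(\Lam)/(2\delta)$ of them suffice.
\end{proposition}

\begin{proof}
(i) Let $0<\eta\le\delta/2$. Multiply $\mu$ by a strictly positive Schwartz function with spectrum in $B_\eta$. The support is unchanged, and the masses now decay faster than any power. We keep the name $\mu$ for the new measure, and use Sections \ref{secgap} and \ref{secalg} with $\delta-\eta$ in place of $\delta$.

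For $\xi\in\R^n$ let $\chi_\xi(\lam)=e^{-2\pi i\dotprod{\xi}{\lam}}$. The Fourier transform of $\chi_\xi\mu$ is $\ft\mu(\cdot+\xi)$, so $\chi_\xi\in Y$ for all $\xi\in X$.

If $\Phi$ is continuous on $K$, then the mean of $\Phi(\chi_\xi)$ over $x+B_R$ tends to $\int_K\Phi$, uniformly in $x$. This is clear for the characters of $K$, and follows in general by approximation. Taking $\Phi\ge1_Y$, we conclude that $|Y|\ge\um(X)>0$. So Proposition \ref{alg} applies.

\medskip
(ii) Choose an isomorphism $\pi:\Z^r\to G$, and extend it to a linear map $\C^r\to\C^n$. Let $k(\lam)\in\Z^r$ correspond to $\lam\in\Lam$. Let $Z$ be the Zariski closure of $k(\Lam)$ in $\C^r$.

Apply Proposition \ref{alg}(i) to each coordinate $k_i$. We get polynomials $Q_i$ of the form \eqref{Q} such that $Q_i(\pi(k),k_i)=0$ on $Z$. So $\pi$ has finite fibers on $Z$, and $\dim Z\le n$. Moreover,
\begin{equation}\label{linear}
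|k(\lam)|\le C(1+|\lam|),\qquad\lam\in\Lam .
\end{equation}

Let $Z_1,\dots,Z_N$ be the irreducible components of $Z$. The integer points of each $Z_j$ are Zariski dense in it, so $Z_j$ is defined over $\Q$. Each $Z_j$ contains a point of $k(\Lam)$ that lies on no other component. Choose a polynomial $P_j$ that vanishes on the other components but not at this point, and put
\[
\nu_j=\sum_{\lam\in\Lam}P_j(k(\lam))\,a_\lam\delta_\lam .
\]
These are non-zero finite measures with disjoint supports $\Lam_j$, and $k(\Lam_j)\subset Z_j$.

\medskip
(iii) The group $K$ is now the torus $\R^r/\Z^r$. Let $\chi_0$ be a density point of $Y$. For $\xi$ in the shell $\partial\Omega+B_{\delta-\eta}$, the function $\chi\mapsto\ft{\chi\mu}(\xi)$ vanishes on $Y$, and it is smooth by \eqref{linear}. Hence all its derivatives vanish at $\chi_0$. Differentiation on $K$ multiplies the masses by polynomials in $k(\lam)$. Therefore every measure $\chi_0\nu_j$ is split.

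By \eqref{recover}, $[\chi_0\nu_j]\not\equiv0$. So Lemma \ref{rank}, with $m=1$, gives
\begin{equation}\label{dens}
D_\#(\Lam_j)\ge c(n)\,\delta^n .
\end{equation}
Adding these inequalities, we obtain $N\le C(n)D_\#(\Lam)\,\delta^{-n}$.

\medskip
(iv) By \eqref{linear} and \eqref{dens}, the variety $Z_j$ has at least $cR^n$ integer points of norm at most $R$, for all large $R$. Since $\dim Z_j\le n$, Theorem P shows that $Z_j$ has dimension $n$ and degree $1$. So it is an affine subspace. Its integer points are Zariski dense in it, hence they form a coset of a group of rank $n$. The map $\pi$ has finite fibers on $Z_j$, so it is injective there. Thus $\pi(Z_j\cap\Z^r)$ is a translated lattice in $\R^n$. These $N$ sets cover $\Lam$.

\medskip
(v) Let $n=1$. A u.d.\ set that carries a non-zero finite measure with a spectral gap of length $a$ has $D_\#\ge a$. This follows from \cite{mp}, as noted in \cite[Section 4.1]{lo15}. Applied to $\chi_0\nu_j$, it improves \eqref{dens} to $D_\#(\Lam_j)\ge2(\delta-\eta)$. It remains to let $\eta\to0$.
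\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $0<\delta<a/2$ and $X_0=\R\setminus S_\delta$. By assumption, $\theta=\um(X_0)>0$. Take a sequence of intervals, with lengths tending to infinity, in which the relative measure of $X_0$ tends to $\theta$. The same limit holds for each of the sets $X_0-2\rho j$, $0\le j\le\lceil1/\theta\rceil$. Hence two of these sets have an intersection of positive upper density.

So for some $r\ge\rho$ we have $\um\bigl((X_0+r)\cap(X_0-r)\bigr)>0$. Apply Proposition \ref{main} with $\Omega=(-r,r)$, and then let $\delta\to a/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\Omega=B_\rho$, and note that $\delta\le\rho/2$. The shell $\Sigma=\{\rho-2\delta\le|x|\le\rho+2\delta\}$ has measure at most $C\rho^{n-1}\delta$. If $\xi\notin X$, then $\xi+\Sigma$ contains a ball of radius $\delta$ centered at a point of $S$. Hence $|S_\delta\cap(\xi+\Sigma)|\ge|B_\delta|$. Averaging in $\xi$ over large balls gives
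\[
1-\um(X)\le\frac{|\Sigma|}{|B_\delta|}\,\lm(S_\delta)\le C(n)\,\bigl(\delta\,d(\Lam)\bigr)^{1-n}\,\lm(S_\delta).
\]
If the constant in \eqref{thin} is small enough, then $\um(X)>0$, and Proposition \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $\xi\in\R^n$, let $U_\xi$ be the union of $B_\rho$ and of all components of $S_\delta-\xi$ that meet its closure. These open sets lie in one fixed ball. Each component of $S_\delta-\xi$ is either contained in $U_\xi$ or disjoint from it, so $\xi+\partial U_\xi$ does not meet $S_\delta$.

Fix a grid of closed cubes of diameter $\delta/2$. Let $\Omega_\xi$ be the interior of the union of the cubes that meet $U_\xi$. Then $\Omega_\xi\supset U_\xi\supset B_\rho$, and every point of $\partial\Omega_\xi$ is within distance $\delta/2$ of $\partial U_\xi$. So $\xi+\partial\Omega_\xi$ does not meet $S_{\delta/2}$.

Only finitely many sets $\Omega$ occur as $\Omega_\xi$. The corresponding sets $X$, defined with $\delta/2$, cover $\R^n$. One of them has $\um(X)>0$, and Proposition \ref{main} applies.
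\end{proof}

\section{Remarks}\label{secrem}

1. Unlike in \cite{lo15}, translates of a single lattice do not suffice in Theorem \ref{thm1}. The integers at distance at least $1/8$ from $\sqrt2\,\Z$ form a relatively dense set. By \cite{mp}, this set carries a non-zero finite measure $\nu$ with a spectral gap. The support of $\nu$ is infinite, and the gap repeats with period $1$. Add to $\nu$ the unit masses on $\sqrt2\,\Z$. The sum satisfies the assumptions of Theorem \ref{thm1}, but no finite union of translates of one lattice contains its support.

2. No finite number of gaps can replace the assumption of Theorem \ref{thm1}. Take the main example of \cite{ks} with the basic frequencies $1$ and $1+\eps$, where $\eps>0$ is small and irrational. Its support is u.d., has density $2+\eps$, and meets every arithmetic progression in a finite set. Its spectrum lies in the union of the intervals $\pm[k,k+k\eps]$, $k=0,1,2,\dots$ So it has at least $1/(2\eps)$ gaps of length $1/2$.

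We do not know whether infinitely many gaps of a fixed length suffice, with no condition on their density. We also do not know whether Theorem \ref{thm3} holds for $n>1$ if one assumes only that $S_\delta$ contains no arbitrarily long line segments.

3. Compact tori and Zariski closures are also central in \cite{ak,wei}. There the torus is dual to the group generated by a discrete spectrum. Here it is dual to the group generated by the support, and this is why the spectrum may have positive measure.

\begin{thebibliography}{99}

\bibitem{ak} L. Alon, M. Kummer, \emph{A characterization of uniformly discrete crystalline measures with unit weights}, preprint (2026), arXiv:2611.24286.

\bibitem{bst} M. Baake, N. Strungaru, V. Terauds, \emph{Pure point measures with sparse support and sparse Fourier--Bohr support}, Trans. London Math. Soc. \textbf{7} (2020), 1--32.

\bibitem{bg} Yu. A. Brudnyi, M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. \textbf{7} (1973), 345--356.

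\bibitem{fa16} S. Yu. Favorov, \emph{Fourier quasicrystals and Lagarias' conjecture}, Proc. Amer. Math. Soc. \textbf{144} (2016), 3527--3536.

\bibitem{fa19} S. Yu. Favorov, \emph{Large Fourier quasicrystals and Wiener's theorem}, J. Fourier Anal. Appl. \textbf{25} (2019), 377--392.

\bibitem{ks} P. Kurasov, P. Sarnak, \emph{Stable polynomials and crystalline measures}, J. Math. Phys. \textbf{61} (2020), 083501.

\bibitem{lo15} N. Lev, A. Olevskii, \emph{Quasicrystals and Poisson's summation formula}, Invent. Math. \textbf{200} (2015), 585--606.

\bibitem{lo17} N. Lev, A. Olevskii, \emph{Fourier quasicrystals and discreteness of the diffraction spectrum}, Adv. Math. \textbf{315} (2017), 1--26.

\bibitem{lr} N. Lev, G. Reti, \emph{Crystalline temperate distributions with uniformly discrete support and spectrum}, J. Funct. Anal. \textbf{281} (2021), 109072.

\bibitem{lev} B. Ya. Levin, \emph{Distribution of zeros of entire functions}, revised edition, Amer. Math. Soc., 1980.

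\bibitem{mp} M. Mitkovski, A. Poltoratski, \emph{P\'olya sequences, Toeplitz kernels and gap theorems}, Adv. Math. \textbf{224} (2010), 1057--1070.

\bibitem{pila} J. Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque \textbf{228} (1995), 183--187.

\bibitem{wei} D. Wei, \emph{Fourier quasicrystals with positive integer masses are sections of Lee--Yang cycles}, preprint (2026), arXiv:2610.10652.

\end{thebibliography}

\end{document}
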